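# Bergman embeddings and plurisubharmonic potentials on complete $d$-bounded Kähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen and Wu proved that a complete Kähler manifold whose Kähler form has a bounded primitive has an infinite-dimensional Bergman space, and asked whether its Bergman map is an embedding. We prove that it is. We also replace boundedness of the primitive by an optimal growth condition. The main step constructs a potential with self-bounded gradient from a self-bounded one-form. As a further consequence, the universal cover of every compact Kähler hyperbolic manifold is Stein and hyperconvex.

## 1. Results

Throughout, $M$ is a connected complex manifold of dimension $n\ge1$, and $A^2(M)$ is the Hilbert space of $L^2$ holomorphic $n$-forms. The *Bergman map* $\iota:M\dashrightarrow\mathbb P(A^2(M)^*)$ sends a point to the line of evaluation functionals there. A Kähler form $\omega$ is *$d$-bounded* if $\omega=d\beta$ for a smooth bounded real one-form $\beta$. A compact Kähler manifold is *Kähler hyperbolic* if its Kähler form becomes $d$-bounded on the universal cover.

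For a real one-form $a$, put $Ja=i(a^{0,1}-a^{1,0})$. We write $d^cf=Jdf$, and "psh" for plurisubharmonic.

**Previous results.** Gromov [G] proved that $\dim A^2(M)=\infty$ for the universal cover of a Kähler hyperbolic manifold. Bei, Diverio, Eyssidieux and Trapani [BDET] extended this to weakly Kähler hyperbolic manifolds. Without a compact quotient, the best result I know is that of Chen and Wu [CW]: $\dim A^2(M)=\infty$ for every complete $d$-bounded Kähler manifold. They ask whether $\iota$ is then an embedding.

For universal covers of Kähler hyperbolic manifolds, Wang [W, proof of Theorem 4.2] obtained separation of points and tangent vectors. He assumed in addition that the cover is weakly pseudoconvex and carries a nonpositive strictly psh function.

Our first theorem answers the question of Chen and Wu under a weaker hypothesis, and shows that this hypothesis is sharp.

**Theorem 1.** *Let $b:[0,\infty)\to(0,\infty)$ be continuous and nondecreasing, and put $\Lambda(r)=\int_0^r ds/b(s)$. Consider the condition*
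$$\int_0^\infty b(r)e^{-\Lambda(r)}\,dr<\infty. \tag{$*$}$$

*(a) Assume $(*)$. Let $(M,\omega)$ be complete Kähler, with $\omega=d\beta$ and $|\beta|\le b(r)$, where $\beta$ is smooth and $r$ is the distance from a fixed point. Then any prescribed jets of finite order at finitely many distinct points are realized by an element of $A^2(M)$. The map $\iota$ is defined everywhere, is an immersion, and is a homeomorphism onto its image. In particular, the Bergman metric exists.*

*(b) If $(*)$ fails, then $\mathbb C^n$ has a complete Kähler metric $\omega=d\beta$ with $|\beta|\le b(r)$, although $A^2(\mathbb C^n)=0$.*

Condition $(*)$ holds for constant $b$. For $b(r)=cr+C$ it holds exactly when $c<1/2$. Thus (a) covers every primitive of sublinear growth. No curvature assumption is made.

The main step passes from Gromov's condition on a one-form to a condition of Donnelly–Fefferman type [DF] on a potential.

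**Theorem 2.** *Let $(M,\omega)$ be complete Kähler. Let $\gamma$ be a smooth real one-form such that*
$$\Omega:=(d\gamma)^{1,1}>0,\qquad \gamma\wedge J\gamma\le\Omega .$$
*Then there is a psh function $\varphi\in W^{1,2}_{\rm loc}(M)$ such that, as currents,*
$$dd^c\varphi\ \ge\ d\varphi\wedge d^c\varphi+c_n\Omega,\qquad c_n=\frac1{1152\,n}.$$
*If $\Omega=\omega$, one can also arrange that $\int_M e^{-(n+1)\varphi}\,\omega^n<\infty$.*

In coordinates, write $\omega_0=dd^c|z|^2$. We say that $(M,\omega)$ has *bounded geometry* if its Ricci curvature is bounded below and, for a fixed $A$, every point is the centre of a holomorphic chart onto $\{|z|<4\}$ in which $A^{-1}\omega_0\le\omega\le A\omega_0$. Every covering of a compact Kähler manifold has this property.

**Theorem 3.** *A complete $d$-bounded Kähler manifold of bounded geometry has a smooth exhaustion function $F$ with*
$$|dF|\le C,\qquad C^{-1}\omega\le dd^cF\le C\omega .$$
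*It is therefore Stein and hyperconvex. In particular, this holds for the universal cover of every compact Kähler hyperbolic manifold.*

Thus Shafarevich's holomorphic convexity conjecture holds for Kähler hyperbolic manifolds. It was known for projective manifolds with linear fundamental group [EKPR]. A counterexample to the general conjecture, with large fundamental group, is announced in [O].

Bounded geometry cannot simply be dropped from Theorem 3. For $n\ge2$ the punctured ball is not Stein, yet the metric $dd^c(-\log(-\log|z|^2))$ on it is complete and $d$-bounded.

The question in [CW] about the other middle bidegrees is not addressed here.

**Sources of the method.** We use Hahn–Banach duality as in Lamari [L]. We combine a Monge–Ampère equation with the Cauchy–Schwarz inequality as in the work of Chiose [C] and Popovici [P] on compact manifolds. Enlarging a metric conformally near the boundary of a large domain is an idea from Ricci flow, used by Hochard and by Lee and Tam (see [LT]). In our argument, a Hardy inequality coming from $\gamma$ replaces the intersection numbers of the compact case.

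## 2. Tools

If $S$ is a semipositive $(n-1,n-1)$-form, $a,a'$ are real one-forms and $h$ is a Hermitian metric, then pointwise
$$|a\wedge a'\wedge S|^2\le(a\wedge Ja\wedge S)(a'\wedge Ja'\wedge S),\qquad a\wedge Ja\le|a|_h^2\,h. \tag{1}$$
We use the following known results.

**(A) The Dirichlet problem** [GL, Theorem 1.1]. Let $(\overline D,h)$ be a compact Hermitian manifold of dimension $n\ge2$ with nonempty smooth boundary, not necessarily pseudoconvex. Let $\Phi>0$ be smooth on $\overline D\times\mathbb R$. Suppose that a smooth $\underline u$ satisfies $h+dd^c\underline u>0$ and $(h+dd^c\underline u)^n\ge\Phi(z,\underline u)h^n$. Then there is $u\in C^\infty(\overline D)$ with
$$h+dd^cu>0,\qquad (h+dd^cu)^n=\Phi(z,u)h^n,\qquad u=\underline u\ \text{ on }\partial D .$$

**(B) The $L^2$ estimate** [D, Théorème 5.1]. Let $M$ admit a complete Kähler metric. Let $L$ be a Hermitian holomorphic line bundle with curvature $\Theta_L$, defined as $dd^c$ of a local weight. Let $\Psi$ be locally the sum of a psh function and a smooth function, with $\Theta_L+dd^c\Psi\ge\Theta$ for a continuous form $\Theta>0$. Then every $\bar\partial$-closed $L$-valued $(n,1)$-form $f$ can be written $\bar\partial u$ with
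$$\int|u|^2e^{-\Psi}\le2\int|f|^2_\Theta\, e^{-\Psi}\,dV_\Theta,$$
provided the right side is finite. The left side does not depend on a metric on $M$. Except in §6, $L$ is trivial.

**(C) Extension from a point** [OT]. If $\phi$ is psh on a ball of centre $w$ and radius $\ell$ in $\mathbb C^n$, and $\phi(w)>-\infty$, there is a holomorphic $f$ on the ball with $f(w)=1$ and $\int|f|^2e^{-\phi}\le C_n\ell^{2n}e^{-\phi(w)}$.

**(D) Uniform integrability** (Skoda's lemma together with [DK, Theorem 0.2]). Normalize Lelong numbers by
$$\nu(g,x)=\lim_{\eta\to0}\frac{\sup_{|z-x|\le\eta}g}{\log\eta^2}.$$
If psh functions $g_j$ converge to a psh function $g$ in $L^1_{\rm loc}$, and $\nu(g,\cdot)<1$ on a compact set $Y$, then $\limsup_j\int_Ye^{-g_j}<\infty$.

We also use textbook facts [GZ]: the compactness theorem for psh functions, Hartogs' lemma, the Chern–Levine–Nirenberg inequality, and the fact that a family of psh functions bounded in $L^1_{\rm loc}$ is bounded in $L^p_{\rm loc}$ for every $p<\infty$.

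## 3. A Monge–Ampère equation and a Hardy inequality

In §§3–4 we assume the hypotheses of Theorem 2. Then $M$ is noncompact, since otherwise $0<\int\Omega\wedge\omega^{n-1}=\int d\gamma\wedge\omega^{n-1}=0$.

**Lemma 4.** *Let $K\subset M$ be compact and $0<\sigma\le1$. Let $\mu\ge0$ be a smooth $(n,n)$-form supported in $K$, of mass $m>0$. There is a smooth function $u$ near $K$ such that*
$$\alpha=\sigma^2\omega+dd^cu,\qquad V=\sigma-u,\qquad v=\max(-u,0)$$
*have the following properties.*

*(i) On $K$ we have $\alpha>0$, $V\ge\sigma/2$ and $V\alpha^n\ge\mu$.*

*(ii) $\int_Kv^2\,\Omega\wedge\alpha^{n-1}\le36m$.*

*(iii) If $\Omega=\omega$, then $\int_Kv^{n+1}\omega^n\le C_nm$.*

**Proof.** Put
$$N=2\max_K\frac{\mu}{(\sigma^2\omega)^n},\qquad \delta=\frac1{4n^2\sqrt N}.$$

*Step 1: a background metric and a subsolution.* By completeness, there is a smooth function $s$ with $|ds|\le\delta$, with $s>2/\sigma$ on $K$, and with $\{s\ge0\}$ compact. Choose a smooth function $\zeta$ on $(0,\infty)$ such that $0\le\zeta'\le1$, $\zeta(t)=t$ near $0$, and $\zeta(t)=1/\sigma$ for $t\ge2/\sigma$.

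On $\{s>0\}$ define $h=\zeta(s)^{-2}\omega$ and $\theta=-2\,d\log\zeta(s)$. Then
$$h=\sigma^2\omega\ \text{ near }K,\qquad h\ge s^{-2}\omega,\qquad dh=\theta\wedge h,\qquad|\theta|_h\le2\delta. \tag{2}$$

Choose $A>0$ with $dd^cs\le A\omega$ on $\{s\ge0\}$. Then
$$dd^c(-\log s)\ge-As^{-1}\omega\ge-As\,h .$$
Fix $0<s_1<2/\sigma$ with $As_1\le1/2$. Let $g$ be smooth and convex on $\mathbb R$, with $g=0$ on $(-\infty,0]$, $0\le g'\le1$ and $g(+\infty)=+\infty$. Choose a regular value $s_0\in(0,s_1)$ of $s$ with $g(\log(s_1/s_0))\ge N$. Set
$$D=\{s>s_0\},\qquad \underline u=g(\log(s_1/s))-g(\log(s_1/s_0)).$$
On $\overline D$ we have $\underline u\le0$ and $h+dd^c\underline u\ge h/2$. Moreover $\underline u=0$ on $\partial D$, and near $K$ the function $\underline u$ is a constant $\le-N$.

*Step 2: the equation.* Choose $\tau>0$ with $n\tau\le\sigma/2$ and $\tau\int_Dh^n\le m$. Let $\kappa$ be a smooth positive increasing function on $\mathbb R$ with $\kappa(t)=1/(\sigma-t)$ for $t\le\sigma/2$. Consider
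$$\alpha:=h+dd^cu>0,\qquad \alpha^n=2^{-n}e^{u/\tau}h^n+\kappa(u)\mu,\qquad u|_{\partial D}=0. \tag{3}$$
The function $\underline u$ is a subsolution. Off $K$ this follows from $h+dd^c\underline u\ge h/2$. On $K$ it follows from $2^{-n}h^n+\mu/N\le h^n$.

So (A), applied to each component of $D$, gives a smooth solution $u$. If $n=1$, the equation is semilinear and the constant $\tau\log2$ is a supersolution, so the usual method of sub- and supersolutions applies instead.

At an interior maximum of $u$ we have $\alpha\le h$, so $u\le n\tau\log2\le\sigma/2$. At an interior negative minimum we have $\alpha\ge h$, so $h^n/2\le\mu/(\sigma-u)$. Such a point lies in $K$, and $\sigma-u\le N$ there. Hence
$$-N\le u\le\sigma/2\quad\text{on }\overline D .$$
This proves (i). Since $ve^{-v/\tau}\le\tau$ and $v\le V$, equation (3) also gives
$$\int_Dv\,\alpha^n\le\tau\int_Dh^n+m\le2m. \tag{4}$$

*Step 3: the Hardy inequality.* We claim that for $1\le p\le n$,
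$$\int_Dv^{p+1}\,\Omega\wedge\omega^{p-1}\wedge\alpha^{n-p}\le2(p+2)^2\int_Dv^p\,\omega^{p-1}\wedge\alpha^{n-p+1}. \tag{5}$$
Together with (4), the case $p=1$ gives (ii). If $\Omega=\omega$, chaining the cases $p=1,\dots,n$ gives (iii).

To prove (5), put $l=n-p+1$. For $0\le k\le l-1$ define
$$S_k=\omega^{p-1}\wedge\alpha^k\wedge h^{l-1-k},$$
$$I_k=\int_Dv^{p-1}dv\wedge d^cv\wedge S_k,\qquad H_k=\int_Dv^{p+1}\Omega\wedge S_k .$$
For $0\le k\le l$ define
$$E_k=\int_Dv^p\,\omega^{p-1}\wedge\alpha^k\wedge h^{l-k}.$$
All these numbers are finite and nonnegative. Let $I,H,E$ be their respective maxima over $k$.

Since $d\omega=0$ and $d\alpha=dh=\theta\wedge h$, we have
$$dS_k=\theta\wedge\big(kS_{k-1}+(l-1-k)S_k\big).$$
The two coefficients have sum less than $n$. By (1), (2) and $v\le N$,
$$\int_Dv^{p+1}\theta\wedge J\theta\wedge S_j\le4\delta^2NE_j\le\frac{E}{4n^4}.$$
The Cauchy–Schwarz inequality and $\gamma\wedge J\gamma\le\Omega$ now give
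$$\Big|\int_Dv^pd^cv\wedge dS_k\Big|\le\frac{\sqrt{IE}}{2n},\qquad \Big|\int_Dv^{p+1}\gamma\wedge dS_k\Big|\le\frac{\sqrt{HE}}{2n}. \tag{6}$$

The function $v$ is Lipschitz and vanishes on $\partial D$. Stokes' theorem for $v^pd^cu\wedge S_k$ gives
$$E_{k+1}-E_k=pI_k-\int_Dv^pd^cv\wedge dS_k .$$
Summing and using (6), we obtain for every $k\le l$
$$E_k+p\sum_{j=k}^{l-1}I_j\le E_l+\tfrac12\sqrt{IE}.$$
Therefore $\max(E,I)\le2E_l$.

For reasons of bidegree, $d\gamma\wedge S_k=\Omega\wedge S_k$. Stokes' theorem for $v^{p+1}\gamma\wedge S_k$, followed by (1) and (6), gives
$$H_k=-(p+1)\int_Dv^pdv\wedge\gamma\wedge S_k+\int_Dv^{p+1}\gamma\wedge dS_k\le(p+1)\sqrt{IH}+\sqrt{EH}.$$
Hence $H\le2(p+2)^2E_l$. The left side of (5) is $H_{l-1}$, so (5) follows. ∎

## 4. Proof of Theorem 2

For $\varphi\in W^{1,2}_{\rm loc}$ put
$$Q(\varphi)=dd^c\varphi-d\varphi\wedge d^c\varphi .$$
Let $\mathcal T$ be the cone of smooth, compactly supported, semipositive $(n-1,n-1)$-forms. For $T\in\mathcal T$ put $m(T)=\int\Omega\wedge T$. The function
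$$\varphi\mapsto\langle Q(\varphi),T\rangle=\int\varphi\,dd^cT-\int d\varphi\wedge d^c\varphi\wedge T$$
is concave. It is upper semicontinuous under weak convergence in $W^{1,2}_{\rm loc}$.

Fix $T_0\in\mathcal T$ with $m(T_0)=1$, and put $\mu_0=\Omega\wedge T_0$. Consider the convex set
$$\mathcal C=\Big\{\varphi\in W^{1,2}_{\rm loc}(M):\ Q(\varphi)\ge0,\ \int\varphi\,\mu_0=0\Big\}.$$

**Compactness.** Suppose that functions $\varphi_j$ are defined on open sets increasing to $M$, with $\int\varphi_j\mu_0=0$ and $Q(\varphi_j)\ge-\varepsilon_j\omega$, where $\varepsilon_j\to0$. Test against $\xi^2\omega^{n-1}$, with $\xi$ a cutoff function, and use (1). This gives
$$\int\xi^2|d\varphi_j|^2\omega^n\le C\int(|d\xi|^2+\xi^2)\,\omega^n .$$
By the Poincaré inequality and Rellich's theorem, a subsequence converges weakly in $W^{1,2}_{\rm loc}$, strongly in $L^2_{\rm loc}$ and almost everywhere. The limit lies in $\mathcal C$.

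In particular, $\mathcal C$ is compact in $L^2_{\rm loc}$, and each $\langle Q(\cdot),T\rangle$ is upper semicontinuous on it. The functional
$$P(\varphi)=\int_Me^{-(n+1)\varphi}\omega^n\in(0,\infty]$$
is convex, and it is lower semicontinuous by Fatou's lemma.

**Lemma 5.** *For each $T\in\mathcal T$ there is $\varphi\in\mathcal C$ with $\langle Q(\varphi),T\rangle\ge2c_nm(T)$. If $\Omega=\omega$ and $T\ge T_0$, one can also arrange that $P(\varphi)\le C_1m(T)$, with $C_1$ independent of $T$.*

**Proof.** We may assume $m=m(T)>0$. Apply Lemma 4 to $\mu=\Omega\wedge T$, along a sequence in which $\sigma\to0$ and the interiors of the sets $K$ exhaust $M$.

Fix a compact set $Y$. For all late terms of the sequence,
$$\int_{Y\cap\{V\le1\}}\frac\mu V\le\int_{Y\cap\{u>-2\}}(\omega+dd^cu)^n\le C(Y), \tag{7}$$
where $C(Y)$ is independent of $T$ and $\sigma$. The last inequality is the Chern–Levine–Nirenberg inequality for $\max(u,-2)$, which is $\omega$-psh with values in $[-2,1]$ on a fixed neighbourhood of $Y$.

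Take $Y=\operatorname{supp}T$. Then $\mu\{V<2\sigma\}\le2\sigma C(Y)$, so eventually the set $X=K\cap\{V\ge2\sigma\}$ has $\mu(X)\ge m/2$. On $X$ we have $v\ge V/2$.

Let $t=\operatorname{tr}_\alpha\Omega=n\,\Omega\wedge\alpha^{n-1}/\alpha^n$. By Lemma 4(i) and (ii),
$$\int_XtV\mu\le\int_XtV^2\alpha^n\le4n\int_Kv^2\Omega\wedge\alpha^{n-1}\le144\,nm .$$
Since $\Omega\le t\alpha$, we have $\mu\le t\,\alpha\wedge T$. Thus
$$\int\frac{\alpha\wedge T}V\ge\int_X\frac\mu{tV}\ge\frac{\mu(X)^2}{\int_XtV\mu}\ge\frac m{576\,n}=2c_nm. \tag{8}$$

On $K$ put $\varphi_\sigma=-\log V+\int(\log V)\,\mu_0$. Then
$$Q(\varphi_\sigma)=\frac{dd^cu}V=\frac{\alpha-\sigma^2\omega}V\ge\frac\alpha V-2\sigma\omega .$$
By compactness and (8), a subsequence converges to some $\varphi\in\mathcal C$ with $\langle Q(\varphi),T\rangle\ge2c_nm$.

Now suppose that $\Omega=\omega$ and $T\ge T_0$. Then $\mu\ge\mu_0$, and (7) gives $\int(\log V)\mu_0\ge-C_0$ with $C_0=C(\operatorname{supp}T_0)$. Hence $e^{-\varphi_\sigma}\le e^{C_0}(v+\sigma)$. Lemma 4(iii) and Fatou's lemma give the bound on $P(\varphi)$. ∎

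It remains to find one $\varphi$ that works for all $T$. Put
$$f_T(\varphi)=\langle Q(\varphi),T\rangle-c_nm(T).$$
If $\Omega\ne\omega$, put $f_*=0$. If $\Omega=\omega$, put
$$f_*=C_2-\frac{c_n}{C_1}P,\qquad C_2=\max_{\mathcal C}\langle Q(\cdot),T_0\rangle .$$
All these functions are concave and upper semicontinuous on $\mathcal C$. Moreover,
$$\text{for every }T\in\mathcal T\text{ there is }\varphi\in\mathcal C\text{ with }f_*(\varphi)+f_T(\varphi)\ge0. \tag{9}$$
If $\Omega\ne\omega$, this follows directly from Lemma 5. If $\Omega=\omega$, apply Lemma 5 to $T+T_0$. The resulting $\varphi$ satisfies
$$f_T(\varphi)\ge c_n(m(T)+1)-C_2\ge-f_*(\varphi).$$

Given $T_1,\dots,T_k\in\mathcal T$, consider
$$Z=\{y\in\mathbb R^{k+1}:\ y_0\le f_*(\varphi)\text{ and }y_i\le f_{T_i}(\varphi)\ (1\le i\le k)\text{ for some }\varphi\in\mathcal C\}.$$
This set is nonempty, closed and convex. Suppose that $0\notin Z$. Then there are real numbers $t_i$ with $\sup_Z\sum t_iy_i<0$. They are nonnegative, because $Z$ is stable under decreasing a coordinate. Since $y_0$ is bounded above on $Z$, we may increase $t_0$ slightly and then normalize so that $t_0=1$. This contradicts (9) for $T=\sum_{i\ge1}t_iT_i$.

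So $0\in Z$. The closed sets $\{f_*\ge0\}$ and $\{f_T\ge0\}$, for $T\in\mathcal T$, therefore have the finite intersection property. By compactness they have a common point $\varphi$. It satisfies $Q(\varphi)\ge c_n\Omega$, and $P(\varphi)<\infty$ if $\Omega=\omega$. Since $dd^c\varphi\ge0$, it has a psh representative. This proves Theorem 2. ∎

**Corollary 6.** *For $\varphi$ as in Theorem 2, the function $\rho=-e^{-\varphi}$ is psh. The function $\psi=-\log(1-\rho)$ is negative and strictly psh, and $e^{-p\psi}\in L^1_{\rm loc}$ for every $p>0$.*

Here "strictly psh" means that $dd^c\psi$ dominates a continuous positive definite form.

**Proof.** In a chart, take mollifications $\varphi_\varepsilon\downarrow\varphi$. By Jensen's inequality, $Q(\varphi_\varepsilon)\ge c_n\Omega_\varepsilon$, where $\Omega_\varepsilon$ is the mollification of $\Omega$. Since $dd^c(-e^{-\varphi_\varepsilon})=e^{-\varphi_\varepsilon}Q(\varphi_\varepsilon)$, the function $\rho$ is a decreasing limit of psh functions. Similarly,
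$$dd^c\big(-\log(1+e^{-\varphi_\varepsilon})\big)\ge\frac{c_n\Omega_\varepsilon}{1+e^{\varphi_\varepsilon}}.$$
The $\varphi_\varepsilon$ are locally uniformly bounded above, so $\psi$ is strictly psh. Finally, $e^{-p\psi}=(1-\rho)^p$, and psh functions lie in every $L^p_{\rm loc}$. ∎

## 5. Proof of Theorem 1

Fix a smooth function $\chi:\mathbb C^n\to[0,1]$, equal to $1$ on $\{|z|\le1/4\}$ and supported in $\{|z|<1/2\}$. Coordinate unit balls are always taken relatively compact in a larger chart.

### 5.1. The growth condition

Assume $(*)$. Then $\Lambda(\infty)=\infty$. Put
$$q(r)=2e^{\Lambda(r)}\int_r^\infty be^{-\Lambda}.$$
Since $b$ is nondecreasing,
$$q(r)\ge2b(r)^2e^{\Lambda(r)}\int_r^\infty\Lambda'e^{-\Lambda}=2b(r)^2 .$$
Hence $q'=q/b-2b\ge0$.

The locally Lipschitz function $f=1/q(r)$ on $M$ satisfies $|df|\le R:=q'(r)/q(r)^2$ almost everywhere. The function $R$ is continuous, and $f-bR=2b^2f^2>b^2f^2$. By mollification and a partition of unity, there is therefore a smooth $\tilde f>0$ with
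$$\tilde f-b\,|d\tilde f|>b^2\tilde f^2 .$$
For $\gamma=\tilde f\beta$ we obtain
$$(d\gamma)^{1,1}\ge(\tilde f-b|d\tilde f|)\,\omega>b^2\tilde f^2\omega\ge\gamma\wedge J\gamma .$$
So Theorem 2 applies. Let $\psi$ be the function from Corollary 6.

### 5.2. Jets

Once $\psi$ is available, this step is standard. Take disjoint coordinate unit balls centred at the given points, and let $k$ bound the orders of the jets. Let $s$ be a smooth compactly supported $(n,0)$-form that is holomorphic near these points and has the prescribed jets. For large $N$ the weight
$$\Psi=N\psi+(n+k)\sum\chi(z)\log|z|^2,$$
with one summand for each ball, is negative and strictly psh.

The form $\bar\partial s$ vanishes near the centres, and $e^{-N\psi}$ is locally integrable. So (B) gives $u$ with $\bar\partial u=\bar\partial s$ and $\int|u|^2e^{-\Psi}<\infty$. Then $u\in L^2$. Near each centre, $u$ is holomorphic and vanishes to order at least $k+1$. Thus $s-u\in A^2(M)$ has the prescribed jets.

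In particular, $\iota$ is defined everywhere and is an injective immersion.

### 5.3. Uniform control of Green functions

To prove that $\iota^{-1}$ is continuous, we need weights whose poles may escape to infinity. For $y\in M$, consider the psh functions $g\le0$ on $M$ with $g\le\log|z|^2+O(1)$ in coordinates centred at $y$. By the maximum principle, they all satisfy $g\le\log|z|^2$ on a coordinate unit ball. So if this family is nonempty, it has a largest member $G_y$.

**Lemma 7.** *The function $G_y$ exists for every $y$, and the family $\{G_y\}_{y\in M}$ is relatively compact in $L^1_{\rm loc}$. For every psh limit $G$ of this family and every $\lambda>0$, the set $\{\nu(G,\cdot)>2\lambda\}$ is finite.*

**Proof.** Fix $\lambda>0$ and distinct points $x_1,\dots,x_k$, with disjoint coordinate unit balls centred at them. For $0<\eta<1/8$ put
$$\phi=A\psi+\lambda\sum_{i=1}^k\chi(z)\log(|z|^2+\eta^2)\le0 .$$
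For a large $A$, independent of $\eta$, this function is strictly psh. On each ball $\{|z|<2\eta\}$ it satisfies $dd^c\phi\ge\lambda(5\eta)^{-2}\omega_0$.

Let $E$ be the compact set of points in the $k$ balls $\{|z|\le\eta\}$ at which $A\psi\ge\lambda\log\eta^2$. Every $e^{-p\psi}$ is locally integrable, so by Chebyshev's inequality $E$ fills at least half of each ball when $\eta$ is small. On $E$ we have $\phi\ge2\lambda\log\eta^2$.

For a large integer $t$, let $\mathcal H_t$ be the space of holomorphic $n$-forms $s$ with $\int|s|^2e^{-t\phi}<\infty$. Let $B_t=\sum|s_j|^2$, for an orthonormal basis, be its Bergman density. We first bound $B_t$ from below at a point $w\in E$.

Put $\ell=C\eta/\sqrt{t\lambda}$ and $\xi=(z-w)/\ell$, and take $t$ so large that $\ell<\eta$. If the constant $C=C(n)$ is large enough, the weight
$$\Psi=t\phi+n\chi(\xi)\log|\xi|^2$$
is strictly psh and satisfies $dd^c\Psi\ge\ell^{-2}\omega_0$ on $\{|\xi|<1\}$. Take $f$ from (C) for the weight $t\phi$ on this ball. Solve $\bar\partial u=\bar\partial(\chi(\xi)f\,dz)$ by (B), where $dz=dz_1\wedge\dots\wedge dz_n$. Then $\chi(\xi)f\,dz-u$ is holomorphic and equals $dz$ at $w$. Its squared norm in $\mathcal H_t$ is at most $C_n\ell^{2n}e^{-t\phi(w)}$.

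Integrating the resulting lower bound over $E$ gives
$$\int_EB_te^{-t\phi}\ge a_nk\lambda^nt^n,$$
where $a_n>0$ depends only on $n$. From now on take $k$ so large that $a_nk\lambda^n\ge2$.

Let $y\in M$ be arbitrary. The forms vanishing to order at least $t$ at $y$ make up a subspace of $\mathcal H_t$ of codimension at most $t^n$. Its Bergman density $B_t'$ therefore satisfies $\int_EB'_te^{-t\phi}\ge t^n$. So for large $t$ this subspace contains a unit vector $s_t$ such that $g_t=t^{-1}\log|s_t|^2_\omega$ satisfies
$$\sup_Eg_t\ge2\lambda\log\eta^2 .$$

Since $\phi\le0$, the unweighted norm of $s_t$ is at most $1$. Thus $g_t\le O(1/t)$ locally uniformly. By the Schwarz lemma, $g_t\le\log|z|^2+O(1)$ near $y$, uniformly in $t$. Locally, $g_t$ is a psh function plus $1/t$ times a fixed smooth function. Hence a subsequence converges in $L^1_{\rm loc}$ to a member of the family defining $G_y$. By Hartogs' lemma,
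$$\sup_EG_y\ge2\lambda\log\eta^2\qquad\text{for all }y\in M. \tag{10}$$

Since $G_y\le0$, (10) gives relative compactness. By Hartogs' lemma again, (10) holds for every psh limit $G$. Letting $\eta\to0$ gives $\min_i\nu(G,x_i)\le2\lambda$. The points $x_i$ were arbitrary, so fewer than $k$ points have $\nu(G,\cdot)>2\lambda$. ∎

### 5.4. The inverse of the Bergman map is continuous

Suppose that $\iota(y_j)\to\iota(x)$ while the $y_j$ stay outside a neighbourhood $U$ of $x$. After passing to a subsequence, $G_{y_j}\to G$ in $L^1_{\rm loc}$. By Lemma 7, we can choose a coordinate unit ball in $U$, centred at $x$, such that $\nu(2nG,\cdot)<1$ on the shell $Y=\{1/4\le|z|\le1/2\}$.

Fix $N$ so that $N\psi+n\chi\log|z|^2$ is strictly psh, and put
$$\Psi_j=N\psi+n\chi\log|z|^2+nG_{y_j}\le0 .$$
By (D), Corollary 6 and the Cauchy–Schwarz inequality, $\int_Ye^{-\Psi_j}$ is bounded for large $j$. Solve $\bar\partial u_j=\bar\partial(\chi\,dz)$ by (B), with $\Theta$ independent of $j$. The forms $s_j=\chi\,dz-u_j$ are bounded in $A^2(M)$, and
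$$s_j(x)=dz,\qquad s_j(y_j)=0 .$$

The convergence $\iota(y_j)\to\iota(x)$ means that suitable unit evaluation functionals $e_j$ at $y_j$ converge in norm to a unit evaluation functional $e$ at $x$. Then $e(s_j)=(e-e_j)(s_j)\to0$. But $e(s_j)$ is a nonzero constant. This contradiction completes the proof of (a).

### 5.5. Sharpness

Suppose that $(*)$ fails. Choose a smooth function $\ell$ on $(0,\infty)$ with $0<\ell\le b$, such that $\ell=r/2$ near $0$, $\ell\ge b/2$ for large $r$, and $\int_1^\infty(1/\ell-1/b)<\infty$. Define $a(r)$ and $t(r)$ by
$$a'=a/\ell,\qquad t'=\ell/a,$$
with $a=r^2/2$ and $t=\log r$ near $0$. For large $r$ we have $a\le Ce^\Lambda$, so $t'\ge be^{-\Lambda}/(2C)$. Hence $t:(0,\infty)\to\mathbb R$ is a diffeomorphism.

Define $r$ on $\mathbb C^n\setminus\{0\}$ by $t(r)=\log|z|$, and put
$$\beta=a(r)\,d^c\log|z|=\ell(r)\,d^cr .$$
Then
$$\omega:=d\beta=dr\wedge d^cr+a(r)\,dd^c\log|z|>0 .$$
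Near the origin $\beta=\frac14d^c|z|^2$, so $\omega$ is a smooth Kähler form on $\mathbb C^n$. We have $|dr|=1$, and the gradient lines of $r$ are the rays from the origin. Thus $r$ is the distance from $0$. It is proper, so $\omega$ is complete. Finally, $|\beta|=\ell(r)\le b(r)$. This proves (b). ∎

## 6. Proof of Theorem 3

Rescale $\omega$ so that $\omega=d\beta$ with $|\beta|\le1$. Apply Theorem 2 with $\gamma=\beta$ and $\Omega=\omega$. We obtain $\varphi$ with $dd^c\varphi\ge c_n\omega$, such that $\rho=-e^{-\varphi}$ is psh and belongs to $L^{n+1}(M)$.

In the uniform chart centred at $y$, put
$$m(y)=\int_{|z|<2}|\rho|\,\omega_0^n>0 .$$
The charts have uniformly bounded diameter, $M$ is complete, and $\rho\in L^{n+1}$. Hence $m(y)\to0$ as $y$ leaves every compact set. The submean inequality and the local $L^N$ bounds for psh functions give
$$|\rho|\ge C^{-1}m(y)\ \text{ on }\{|z|<1\},\qquad\int_{|z|<1}|\rho|^N\omega_0^n\le C_N\,m(y)^N. \tag{11}$$
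Here and below, constants are independent of $y$.

Regard functions as $n$-forms with values in $L=K_M^{-1}$. The Ricci bound gives $\Theta_L\ge-C\omega$. We can therefore fix $N$ such that, for every uniform chart,
$$\Theta_L+dd^c\big(N\varphi+(n+1)\chi\log|z|^2\big)\ge\omega .$$
Let $\mathcal H$ be the Hilbert space of holomorphic functions with $\|f\|^2=\int|f|^2|\rho|^N\omega^n<\infty$. Let $e_y:\mathcal H\to\mathbb C^{n+1}$ assign to $f$ its $1$-jet in the chart centred at $y$.

The first estimate in (11) and Cauchy's inequalities give
$$|e_yf|^2\le C\,m(y)^{-N}\|f\|^2 .$$
Conversely, let $p$ be an affine function with coefficient vector of norm $1$. Solve $\bar\partial u=\bar\partial(\chi p)$ by (B), using the weight above. By the second estimate in (11), the holomorphic function $f=\chi p-u$ satisfies $\|f\|^2\le Cm(y)^N$. It has the same $1$-jet at $y$ as $p$.

These two bounds show that all eigenvalues of $e_ye_y^*$ lie between $C^{-1}m(y)^{-N}$ and $Cm(y)^{-N}$. Let $B=\sum|f_j|^2$ for an orthonormal basis of $\mathcal H$. The function $B$ is smooth, and
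$$e_ye_y^*=\begin{pmatrix}B&B_{\bar k}\\ B_j&B_{j\bar k}\end{pmatrix}(y).$$
The Schur complement of the upper left entry is $B\cdot\big((\log B)_{j\bar k}\big)$. Consequently $F=\log B$ satisfies
$$F(y)=-N\log m(y)+O(1),\qquad|dF|\le C,\qquad C^{-1}\omega\le dd^cF\le C\omega .$$

Since $m(y)\to0$ at infinity, $F$ is a strictly psh exhaustion. By Grauert's solution of the Levi problem, $M$ is Stein. For small $\varepsilon>0$, the function $-e^{-\varepsilon F}$ is smooth, negative and strictly psh, and tends to $0$ at infinity. So $M$ is hyperconvex. ∎
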